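\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\Cs}{\mathsf C}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Q}{\mathcal Q}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Recovery of residual stress, density and Lam\'e parameters\\ from local dynamic boundary data}
\author{Claude}
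\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a bounded elastic body in $\RR^3$ with smooth density, Lam\'e parameters and residual stress. The residual stress makes the body anisotropic: pressure and shear waves follow two Riemannian metrics which need not be conformal to each other or to the Euclidean metric. The dynamic Dirichlet-to-Neumann map is known to determine the lens relations of these metrics. We prove that this map, given for a sufficiently long finite time on any open piece of the boundary, determines all nine material parameters and the shape of the body. The stress need not be small, and there is no condition on the rays. The proof studies the support and the lower order symbol of an operator that intertwines the two wave equations.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine the residual stress inside an elastic body from waves that are generated and recorded on part of its surface. Residual stress is the stress that remains in a body at rest, for instance after welding or rolling. The question whether dynamic boundary measurements determine it in the interior was studied by Hansen and Uhlmann \cite{HU} and by Rachele \cite{RachRes}. To our knowledge it has remained open. We answer it affirmatively, with the density and the Lam\'e parameters unknown as well.

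Let $\Omega\subset\RR^3$ be a bounded connected open set with smooth boundary. We use the constitutive law of \cite{Rob,HU,RachRes}; see \cite{Hoger,Man} for its mechanical background. The displacement $u$ satisfies
\begin{equation}\label{e:wave}
\rho\,\p_t^2u=Lu,\qquad Lu=\dv\Sigma(u),\qquad
\Sigma(u)=\lambda(\dv u)I+\mu(\nabla u+\nabla u^T)+(\nabla u)R .
\end{equation}
Here $(\nabla u)_{ij}=\p_ju_i$, and the divergence is taken row by row. The density $\rho$, the Lam\'e parameters $\lambda,\mu$ and the symmetric matrix $R$, the \emph{residual stress}, are real and smooth on $\overline\Omega$. We assume only that
\begin{equation}\label{e:pos}
\rho>0,\qquad \lambda+\mu>0,\qquad H:=\mu I+R\ \text{ is positive definite on }\overline\Omega .
\end{equation}
We call $(\Omega;\rho,\lambda,\mu,R)$ a \emph{body}. A physical residual stress also satisfies $\dv R=0$ and has zero traction on $\p\Omega$. These two conditions are allowed but not needed. Shear and pressure waves follow the metrics $g_S$ and $g_P$ dual to
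\begin{equation}\label{e:q}
q_S(x,\xi)=\rho^{-1}\xi\cdot H\xi,\qquad q_P(x,\xi)=q_S(x,\xi)+\kappa\,\xi\cdot\xi,\qquad \kappa=\rho^{-1}(\lambda+\mu).
\end{equation}
Every smooth Riemannian metric occurs as $g_S$ for some body satisfying \eqref{e:pos}.

For $R=0$ much is known. Rachele \cite{Rach00,RachDen} recovered the wave speeds and the density under assumptions on the geodesics. Local versions under convexity conditions are in \cite{SUV,Bha}, and Bhattacharyya, de Hoop, Katsnelson and Uhlmann \cite{BHKU} recovered a piecewise smooth density. The static isotropic problem was recently solved in \cite{OAel,DD}, and Diao, Dong, Durdiev and Zhou \cite{DDDZ} then obtained fixed frequency and finite time uniqueness for isotropic bodies. In all these works both metrics are conformally Euclidean. For general smooth anisotropic stiffness tensors, see \cite{ISSW} for generic determination at the boundary.

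For $R\ne0$, Robertson \cite{Rob} studied identifiability at the boundary from static data. Hansen and Uhlmann \cite{HU} proved that the dynamic data determine the lens relations of $g_P$ and $g_S$. Rachele \cite{RachRes} treated determination at the boundary and obtained partial results in the interior. To pass from lens relations to metrics one needs geometric hypotheses, and even then each metric is found only up to its own diffeomorphism. Sharafutdinov and Wang \cite{SW} treated small stresses by linearization and tensor tomography. Isakov, Wang and Yamamoto \cite{IWY} recovered the stress from a different kind of data, generated by initial states prescribed throughout the body.

Part of our argument resembles the scheme of \cite{BHKU}, which builds on \cite{RachDen,Bha}. There, information that is absent from a principal symbol is read from the next term of the symbol expansion. The resulting equation has a gauge freedom, which is removed by the Saint-Venant operator and unique continuation from the region already recovered. Layer stripping completes the proof. In \cite{BHKU} the symbol is that of a parametrix, and a convex foliation is needed to bring the rays back to the observer.

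We study the symbol of a different operator. If two bodies have the same data, there is a unitary operator $U$ that intertwines their wave equations. We show that the normals to the support of its kernel are characteristic. Next to the region where the bodies are known to agree, this confines the kernel to a thin neighborhood of the diagonal, so $U$ is approximately a first order differential operator. The top term of the intertwining relation leaves a vector field and a function free. The next term gives an overdetermined system for them, which forces them to be much smaller than the thickness of the neighborhood. This in turn forces the thickness to be zero. An elliptic equation then determines the density.

Several ideas are borrowed. The construction of $U$ belongs to the boundary control method \cite{Bel,BK}, and its kernel is an analogue of the Gelfand--Levitan transformation kernel. The device of improving a bound on the range of a transfer operator by means of its moments and interpolation comes from the solution of the anisotropic Calder\'on problem in \cite{OAcal}, where it is applied to harmonic functions. No theorem of \cite{OAcal,OAel,DD,DDDZ} is used. Our unique continuation theorem combines the method of Tataru, H\"ormander and Robbiano--Zuily \cite{Tat,Hor97,RZ} with a second large parameter, which was used for residual stress in \cite{IK}. See \cite{EINT} for the case $R=0$ and \cite{NW} for the static system.

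Let $\Gamma\subset\p\Omega$ be nonempty and relatively open. For a smooth $f$ with compact support in $(0,2T]\times\Gamma$, let $u$ solve \eqref{e:wave} with zero initial data and $u=f$ on $[0,2T]\times\p\Omega$. The \emph{local Dirichlet-to-Neumann map} is
\[
\Lambda^{2T}_\Gamma f=\Sigma(u)\nu\big|_{(0,2T)\times\Gamma},
\]
where $\nu$ is the outer unit normal. Let $d_S$ be the distance function of $g_S$ and put $T_\Gamma=\sup_{x\in\Omega}d_S(x,\Gamma)$. This number is always finite. Objects that belong to a second body carry a tilde.

\begin{theorem}\label{t:main}
Let $(\Omega;\rho,\lambda,\mu,R)$ and $(\tilde\Omega;\tilde\rho,\tilde\lambda,\tilde\mu,\tilde R)$ be bodies such that the sets $\Omega$ and $\tilde\Omega$ coincide in a neighborhood of $\Gamma$. Let $T>\max(T_\Gamma,\tilde T_\Gamma)$. If $\Lambda^{2T}_\Gamma=\tilde\Lambda^{2T}_\Gamma$, then
\[
\Omega=\tilde\Omega\qquad\text{and}\qquad(\rho,\lambda,\mu,R)=(\tilde\rho,\tilde\lambda,\tilde\mu,\tilde R).
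\]
\end{theorem}

\begin{rem}
The problem of \cite{HU,RachRes} is the case $\Omega=\tilde\Omega$, $\Gamma=\p\Omega$. Conjugate points, trapped rays and concave boundaries are allowed in the theorem, and there is no exceptional set of points or of parameters.
\end{rem}

\begin{rem}
The absence of a gauge is due to the presence of two different speeds. If $\mu$ is constant and $\lambda+\mu=0$, then \eqref{e:wave} consists of three copies of $\rho\,\p_t^2u=\dv(H\nabla u)$. Transforming $(\rho,H)$ by a diffeomorphism equal to the identity near $\p\Omega$ then preserves the data.
\end{rem}

\section{Notation and unique continuation}\label{s:not}

We work with a body whose domain is denoted by $M$. Later $M$ will be a slight enlargement of $\Omega$. Functions are vector valued unless the context says otherwise. The dot product is bilinear, and $x=(x',x_3)$.

\subsection*{The elastic operator}

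A direct computation gives
\begin{equation}\label{e:L}
(Lu)_i=\dv(H\nabla u_i)+\p_i\big((\lambda+\mu)\dv u\big)+\nabla\mu\cdot\p_iu-(\p_i\mu)\dv u .
\end{equation}
The last two terms have order one. Hence $A=-\rho^{-1/2}L\rho^{-1/2}$, with the Dirichlet condition, is real, elliptic, self-adjoint and bounded below in $L^2(M)$. The principal part of $-A$ is $a(x,\p)$, where
\begin{equation}\label{e:a}
a(x,\xi)=q_S(x,\xi)I+\kappa\,\xi\xi^T .
\end{equation}
This matrix acts as $q_P$ on $\xi$ and as $q_S$ on $\xi^\perp$, and $q_P>q_S>0$ for real $\xi\neq0$. Elements of $D(A^\infty)=\bigcap_kD(A^k)$ are smooth on $\overline M$ and vanish on $\p M$.

Put $\Cs(t)=\cos(t\sqrt A)$. This is an entire function of $A$, and
\begin{equation}\label{e:cos}
2\Cs(t)\Cs(s)=\Cs(t+s)+\Cs(t-s).
\end{equation}
By \eqref{e:L}, the usual local energy inequality holds for \eqref{e:wave} with the energy density
\[
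\rho|\p_tu|^2+\sum_i\nabla u_i\cdot H\nabla \bar u_i+(\lambda+\mu)|\dv u|^2+|u|^2 .
\]
In particular, waves propagate with bounded Euclidean speed.

\subsection*{Normals of closed sets}

We use exterior normals in the sense of Bony; see \cite[Section 8.5]{Hor1}.

\begin{definition}
Let $F$ be relatively closed in an open subset of $\RR^n$. A vector $N$, possibly zero, is a \emph{normal} of $F$ at $z\in F$ if $N=\nabla\Psi(z)$ for a real $C^2$ function $\Psi$ whose restriction to $F$ has a local maximum at $z$.
\end{definition}

\begin{lemma}\label{l:stab}
Let $F$ and $F_j$ be relatively closed in a neighborhood of $z$. Suppose that $F$ contains every limit point in this neighborhood of every sequence $z_j\in F_j$, and that one such sequence converges to $z$. Then every normal of $F$ at $z$ is a limit of normals of $F_j$ at points converging to $z$.
\end{lemma}

\begin{proof}
After subtracting $|\cdot-z|^2$ from $\Psi$, we may assume that $z$ is the only maximum point of $\Psi$ on $F\cap B$, where $B$ is a small closed ball about $z$. Let $z_j'$ maximize $\Psi$ on $F_j\cap B$. A limit point $z'$ of this sequence lies in $F$ and satisfies $\Psi(z')\ge\Psi(z)$. So $z_j'\to z$, and $\nabla\Psi(z_j')$ is a normal of $F_j$ for large $j$.
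\end{proof}

\subsection*{Unique continuation}

The following analogue of Holmgren's theorem is proved in Appendix \ref{a:ucp}.

\begin{prop}\label{p:ucp}
Let $u$ be a smooth solution of $(\p_t^2+A)u=0$ in an open subset of $\RR\times M$. If $(\sigma,\xi)$ is a normal of $\supp u$ at $(t,x)$, then $\sigma^2\in\{q_P(x,\xi),q_S(x,\xi)\}$.
\end{prop}

It will be important that this includes surfaces whose speed lies between the two wave speeds.

\begin{cor}\label{c:ucp}
Let $V\subset O\subset M$ be nonempty open sets with $O$ connected, and let $d_S$ be computed in $O$. If a smooth solution $u$ on $(-T,T)\times O$ vanishes on $(-T,T)\times V$, then $u(0,x)=0$ whenever $d_S(x,V)<T$. For $O=M$, the same holds for $u=\Cs(t)f$ with $f\in L^2(M)$.
\end{cor}

\begin{proof}
Let $\vartheta(x)=\inf\big(\{T\}\cup\{|t|:(t,x)\in\supp u\}\big)$ and $\vartheta_\eps=(\vartheta^2+\eps)^{1/2}$. These functions are lower semicontinuous. Suppose that a smooth $g$ touches $\vartheta_\eps$ from below at $x_1$. If $\vartheta(x_1)=T$, then $\nabla g(x_1)=0$. Otherwise $g(x)-(t^2+\eps)^{1/2}$ has a local maximum on $\supp u$ at a point over $x_1$, and Proposition \ref{p:ucp} applies with $|\sigma|<1$. In both cases $q_S(x_1,\nabla g)\le1$.

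Now minimize $\vartheta_\eps+k(d_S(\cdot,x_0))$ over a small geodesic ball about any point $x_0$. Here $k$ is smooth, $k'>1$, $k(s)=(1+\eps')s$ up to half the radius, and $k$ tends to infinity at the full radius. By the previous paragraph, the minimum can only be attained at $x_0$. Letting $\eps',\eps\to0$ shows that $\vartheta$ is locally, hence globally, $1$-Lipschitz for $d_S$. Since $\vartheta=T$ on $V$, the first claim follows.

For the second claim, convolve in $t$ with an even mollifier. This replaces $f$ by an element of $D(A^\infty)$ and shortens the time interval arbitrarily little. Then pass to the limit.
\end{proof}

\section{Support and symbol of an intertwining operator}\label{s:U}

Consider two bodies with domains $M$ and $\tilde M$. Throughout this section, $U:L^2(\tilde M)\to L^2(M)$ is a real unitary operator such that
\begin{equation}\label{e:int}
\Cs(t)U=U\tilde\Cs(t),\qquad t\in\RR .
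\end{equation}
Then $AU=U\tilde A$ and $UD(\tilde A^\infty)=D(A^\infty)$. Let $Z\subset M\times\tilde M$ be the support of the Schwartz kernel $U(x,y)$.

\begin{definition}
An open set $V\subset M\cap\tilde M$ is \emph{matched} if the parameters of the two bodies agree on $V$, and $Uf=f$ on $V$ for every $f\in L^2(\tilde M)$.
\end{definition}

Let $V$ be matched. Since $U$ preserves norms, $Uf=f$ everywhere for $f\in L^2(V)$. Taking adjoints gives $U^*g=g$ on $V$ for all $g$. In particular,
\begin{equation}\label{e:diag}
(x,y)\in Z\ \text{ and }\ (x\in V\text{ or }y\in V)\quad\Longrightarrow\quad x=y .
\end{equation}

\subsection{Normals of the support}

\begin{prop}\label{p:normal}
If $(\xi,\eta)$ is a normal of $Z$ at $(x_1,y_1)$, then
\begin{equation}\label{e:char}
q_J(x_1,\xi)=\tilde q_{J'}(y_1,\eta)\qquad\text{for some }J,J'\in\{P,S\}.
\end{equation}
\end{prop}

\begin{proof}
Let $W(t,x,y)$ be the kernel of the operator \eqref{e:int}. We first show that a normal $(\sigma,\xi,\eta)$ of $\supp W$ at any point $(t_0,x_0,y_0)$ satisfies
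\begin{equation}\label{e:charW}
\sigma^2\in\{q_P(x_0,\xi),q_S(x_0,\xi)\}\cap\{\tilde q_P(y_0,\eta),\tilde q_S(y_0,\eta)\}.
\end{equation}
Choose $f_j\in C_c^\infty(B(y_0,1/j))$ such that the support $F_j$ of the smooth solution $\Cs(t)Uf_j$ meets the ball of radius $1/j$ about $(t_0,x_0)$. Limit points of the sets $F_j$ lie in the slice $F=\{(t,x):(t,x,y_0)\in\supp W\}$, and $(\sigma,\xi)$ is a normal of $F$. Lemma \ref{l:stab} and Proposition \ref{p:ucp} show that $\sigma^2$ belongs to the first set in \eqref{e:charW}. The transpose of $W$ is the kernel of $\tilde\Cs(t)U^*$, so $\sigma^2$ belongs to the second set as well.

Now let $\Psi|_Z$ have the local maximum $0$ at $(x_1,y_1)$, with gradient $(\xi,\eta)$. Since $W$ is continuous in $t$ as a distribution in $(x,y)$, we have $(0,x_1,y_1)\in\supp W$. If $(t,x,y)\in\supp W$ is close to this point, finite speed of propagation gives $\hat x$ with $(\hat x,y)\in Z$ and $|\hat x-x|\le C|t|$. Thus $\Psi(x,y)\le C|t|$ on $\supp W\cap B$, for a small closed ball $B$ about $(0,x_1,y_1)$. Maximize
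\[
\Psi(x,y)-|x-x_1|^2-|y-y_1|^2-t^2/\eps
\]
over $\supp W\cap B$. The maximum is nonnegative, so at a maximum point $|t|\le C\eps$ and $|x-x_1|^2+|y-y_1|^2\le C^2\eps$. For small $\eps$ we obtain normals $(\sigma_\eps,\xi_\eps,\eta_\eps)$ of $\supp W$ with $(\xi_\eps,\eta_\eps)\to(\xi,\eta)$. Apply \eqref{e:charW} and let $\eps\to0$.
\end{proof}

\subsection{The support next to a matched set}

For the rest of the section we assume that $\overline{B(0,r_0)}\subset M\cap\tilde M$ and that, for some $\gamma>0$,
\begin{equation}\label{e:V}
V=\{x:|x|<r_0,\ \delta(x)<0\}\ \text{ is matched},\qquad \delta(x)=x_3+\gamma|x'|^2 .
\end{equation}
By continuity, the parameters agree at the origin.

\begin{prop}\label{p:thin}
For every $\eps>0$ there is a neighborhood of $0$ such that $|x-y|\le\eps\max(\delta(x),0)$ for all $(x,y)\in Z$ with $x$ in this neighborhood.
\end{prop}

\begin{proof}
\emph{Step 1: a rough bound.} Let $c$ bound the speed of propagation in $\tilde M$. Suppose that $z\in V$ and $d_S(x,z)<T_1<|y-z|/c$. If $f$ is supported close enough to $y$, then $\tilde\Cs(t)f$ vanishes near $z$ for $|t|<T_1$. So does $\Cs(t)Uf=U\tilde\Cs(t)f$, because $V$ is matched. By Corollary \ref{c:ucp}, $Uf=0$ on $\{d_S(\cdot,z)<T_1\}$, and hence $(x,y)\notin Z$.

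We conclude that $|y-z|\le c\,d_S(x,z)$ for $(x,y)\in Z$ and $z\in V$. For $x$ near $0$ with $\delta(x)\ge0$, let $z$ tend to $x-\delta(x)e_3$. This gives
\begin{equation}\label{e:rough}
|x-y|\le C\delta(x).
\end{equation}

\emph{Step 2: blow-up.} Let $Z_\infty\subset\RR^6$ be the set of all limits of sequences $s_j^{-1}(x_j-p_j,y_j-p_j)$, where $(x_j,y_j)\in Z$, $\delta(p_j)=0$, $p_j\to0$ and $s_j\to0^+$. This set is closed and invariant under positive dilations. It is also invariant under $(x,y)\mapsto(x+v,y+v)$ when $v_3=0$, because $p_j-s_jv$ is at distance $o(s_j)$ from $\{\delta=0\}$. Therefore
\[
Z_\infty\cap\{x_3>0\}=\{(x,y):x_3>0,\ y\in(x',0)+x_3E\},\qquad E=\{y:(e_3,y)\in Z_\infty\}.
\]
The set $E$ is compact by \eqref{e:rough}, and $E\subset\{y_3\ge0\}$ by \eqref{e:diag}. Taking $p_j=x_j-\delta(x_j)e_3$ and $s_j=\delta(x_j)$, we see that the proposition follows if $E\subset\{e_3\}$. We may assume that $E$ is not empty.

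For $\eta\ne0$ put $h(\eta)=\max_{y\in E}\eta\cdot y$ and $\hat\eta=(\eta',h(\eta))$. The linear function $\eta\cdot y-\hat\eta\cdot x$ is nonpositive on $Z_\infty\cap\{x_3>0\}$ and vanishes at a point of $\{e_3\}\times E$. So $(-\hat\eta,\eta)$ is a normal of $Z_\infty$ at that point. Apply Lemma \ref{l:stab} to the sets $s_j^{-1}(Z-(p_j,p_j))$ that produce this point, and then Proposition \ref{p:normal}. Writing $q_J(\xi)$ for $q_J(0,\xi)=\tilde q_J(0,\xi)$, we find that every $\eta\neq0$ satisfies one of the conditions
\[
\text{(a)}\ \ q_P(\hat\eta)=q_S(\eta),\qquad
\text{(b)}\ \ q_S(\hat\eta)=q_P(\eta),\qquad
\text{(c)}\ \ q_J(\hat\eta)=q_J(\eta)\ \text{ for some }J .
\]

\emph{Step 3: exclusion of mode conversion and reflection.} In case (a) we have $q_J(\hat\eta)<q_J(\eta)$ for both $J$. In case (b) we have $q_J(\hat\eta)>q_J(\eta)$ for both $J$. So the three conditions define disjoint closed subsets of the connected set $\RR^3\setminus\{0\}$, and one of them holds for all $\eta$.

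The vectors $\eta$ and $\hat\eta$ lie on the same vertical line. Thus (a) fails for any $\eta\ne0$ that minimizes $q_S$ on its vertical line. Next, $h(-e_3)\le0\le h(e_3)$, so the continuous function $(\p_{\xi_3}q_S)(\hat\eta)$ vanishes at some $\eta\ne0$. There $\hat\eta$ minimizes $q_S$ on the vertical line, and (b) fails. Hence (c) holds for all $\eta$.

Solving the quadratic equations in (c), we see that $h(\eta)$ always equals one of the linear functions
\[
\eta_3,\qquad-\eta_3+l_P(\eta'),\qquad-\eta_3+l_S(\eta'),
\]
where $l_P,l_S$ are fixed linear forms. Away from finitely many planes, $h$ therefore agrees locally with one of these functions. At such points $\nabla h\in E$, so $\p_3h\ge0$, which excludes the last two. Thus $h(\eta)=\eta_3$ for all $\eta$, and $E=\{e_3\}$.
\end{proof}

\subsection{The lower order symbol}

Fix a small $r_1>0$, with $5r_1<r_0$ and $8\gamma r_1<1$. For $|p|<r_1/4$ define the downward cone
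\[
\mathcal C_p=\{x:|x-p|<r_1,\ x_3-p_3<-|x'-p'|\}.
\]
It is convex, lies in $B=\overline{B(0,2r_1)}$ and meets $V$. We call $(p,r)$ \emph{admissible} if $|p|<r_1/4$, $0<r\le r_1$, and $|x-y|\le r$ for all $(x,y)\in Z$ with $x\in\mathcal C_p$.

\begin{prop}\label{p:symbol}
If $r_1$ is small enough, the following statements hold.

(i) There is $C$ such that $|a(p,\xi)-\tilde a(p,\xi)|\le Cr^{3/2}|\xi|^2$ for all admissible $(p,r)$.

(ii) Let $O$ be a ball centered at $0$. If $(p,r)$ is admissible for all $p\in O$ and all $r\in(0,r_1]$, then $Uf=f$ on $O$ for all $f$.
\end{prop}

\begin{proof}
Let $\chi\in C_c^\infty(\tilde M)$ equal $1$ on $B(0,r_0)$. Applying $U$ column by column, define the smooth matrix functions
\[
m_0=U(\chi I),\qquad m_j=U(\chi y_jI)-x_jm_0\quad(j=1,2,3).
\]
On $V$ we have $m_0=I$ and $m_j=0$. Put $m(x,\xi)=\sum_{j=1}^3m_j(x)\xi_j$ and $U_1=m_0+m(x,\p)$. Then $U(\chi f)=U_1f$ for affine $f$. We take $r_1$ so small that $\|m_0-I\|\le1/2$ on $B$, and $\tilde q_P(x,\xi)>q_S(x,\xi)$ for $x\in B$, $\xi\ne0$.

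For $n=1,2$, let $\Oo_n$ be the set of $f\in C^\infty(B)$ such that, for every $k$ and every $\eps>0$,
\[
\|f\|_{C^k(\mathcal C_p)}\le C_{f,k,\eps}\,r^{n-\eps}\qquad\text{for all admissible }(p,r).
\]
It is enough to verify such bounds for the $L^2(\mathcal C_p)$ norm. Indeed, the cones are translates of one Lipschitz domain, so one can interpolate with a high Sobolev norm of the fixed function $f$, with constants independent of $p$. Each $\Oo_n$ is an ideal that is closed under differentiation, and $\Oo_1\Oo_1\subset\Oo_2$. A matrix or a polynomial in $\xi$ is said to lie in $\Oo_n$ if its coefficients do.

\emph{Step 1: approximation of $U$ by $U_1$.} Let $(p,r)$ be admissible, $z\in\mathcal C_p$, and $G=\mathcal C_p\cap B(z,r)$. On $G$ the function $Uf$ depends only on the restriction of $f$ to $B(z,2r)$. Hence
\[
\|Uf\|_{L^2(G)}\le\|f\|_{L^2(B(z,2r))}.
\]
Since $m_j=U(\chi(y_j-z_j)I)-(x_j-z_j)m_0$, this gives $\|m_j\|_{L^2(G)}\le Cr^{5/2}$ for $j=1,2,3$. Let $f\in C_c^\infty(\tilde M)$ and let $f_z$ be its affine Taylor polynomial at $z$. Then
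\[
Uf-U_1f=U(f-\chi f_z)-U_1(f-f_z)
\]
has $L^2(G)$ norm at most $C_fr^{7/2}$. We cover $\mathcal C_p$ by $O(r^{-3})$ such sets $G$ and obtain
\begin{equation}\label{e:approx}
m\in\Oo_1,\qquad Uf-U_1f\in\Oo_2\quad\text{for all }f\in C_c^\infty(\tilde M).
\end{equation}

Since $AU=U\tilde A$, it follows that $(AU_1-U_1\tilde A)f\in\Oo_2$. Take for $f$ the products of $\chi$ with polynomials of degree at most three. This shows that all coefficients of the differential operator $AU_1-U_1\tilde A$ lie in $\Oo_2$. Its terms of order three and two give
\begin{align}
am-m\tilde a&\in\Oo_2,\label{e:E3}\\
D+\sum_{j}(\p_{\xi_j}a)(\p_{x_j}m)+\mathcal R&\in\Oo_2,\qquad D:=am_0-m_0\tilde a .\label{e:E2}
\end{align}
Here $\mathcal R$ is linear in the undifferentiated entries of $m_1,m_2,m_3$, with smooth coefficients.

\emph{Step 2: the top order term.} For orthonormal vectors $\xi,w$, formula \eqref{e:a} gives
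\[
\xi^TD\xi=(q_P-\tilde q_P)\,\xi^Tm_0\xi,\quad
w^TDw=(q_S-\tilde q_S)\,w^Tm_0w,\quad
w^TD\xi=(q_S-\tilde q_P)\,w^Tm_0\xi ,
\]
where all symbols are evaluated at $\xi$. The factors $\xi^Tm_0\xi$, $w^Tm_0w$ and $q_S-\tilde q_P$ do not vanish on $B$. With $m_*=\frac13\tr m_0$, we deduce for $n=1,2$ that
\begin{equation}\label{e:imp}
D\in\Oo_n\quad\Longrightarrow\quad a-\tilde a\in\Oo_n\ \text{ and }\ m_0-m_*I\in\Oo_n .
\end{equation}
By \eqref{e:approx} and \eqref{e:E2}, this applies with $n=1$. Therefore $m(a-\tilde a)\in\Oo_2$, and \eqref{e:E3} gives $[\xi\xi^T,m(x,\xi)]\in\Oo_2$.

Suppose that a matrix $N(\xi)$ is linear in $\xi$ and commutes with $\xi\xi^T$ for all $\xi$. Then $N(\xi)\xi=N(\xi)^T\xi=l(\xi)\xi$ for a scalar $l$. The function $l$ is linear, because $\xi_1(N\xi)_2=\xi_2(N\xi)_1$ shows that $\xi_1$ divides $(N\xi)_1$. The trilinear form $v^T(N(\xi)-l(\xi)I)w$ vanishes if $v=\xi$ or $w=\xi$, so it is a multiple of the determinant. Projecting $m(x,\cdot)$ onto this four-dimensional space of matrices $N$ by a fixed linear projection, we obtain
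\begin{equation}\label{e:gauge}
m(x,\xi)-(X\cdot\xi)I-b\,[\xi\times]\in\Oo_2 .
\end{equation}
Here $[\xi\times]w=\xi\times w$, and the vector field $X$ and the function $b$ are smooth on $B$ and vanish on $V\cap B$. They represent the gauge freedom left by the top order term.

\emph{Step 3: the next term.} Write $\equiv$ for equality modulo the sum of $\Oo_2$ and the ideal generated by $X_1,X_2,X_3,b$. By \eqref{e:imp} with $n=1$,
\[
D=[a,m_0]+m_0(a-\tilde a)\equiv\kappa[\xi\xi^T,m_0]+m_*(a-\tilde a).
\]
Thus \eqref{e:E2} and \eqref{e:gauge} give
\[
\kappa[\xi\xi^T,m_0]+m_*(a-\tilde a)+\sum_j\Big(\tfrac2\rho(H\xi)_jI+\kappa(e_j\xi^T+\xi e_j^T)\Big)\Big((\p_jX\cdot\xi)I+\p_jb\,[\xi\times]\Big)\equiv0 .
\]
Let $\xi,w$ be orthonormal and $v=\xi\times w$. The matrix $a-\tilde a$ is diagonal in this basis. The entries $v^T(\cdot)w$, $w^T(\cdot)\xi$ and $\xi^T(\cdot)w$ give, respectively,
\[
H\xi\cdot\nabla b\equiv0,\qquad
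-w^Tm_0\xi+\xi\cdot\p_wX\equiv0,\qquad
\xi^Tm_0w+\xi\cdot\p_wX+\p_vb\equiv0 .
\]
The first relation means that $\nabla b\equiv0$. Exchange $\xi$ and $w$ in the third relation and add the second. This yields $\xi\cdot\p_wX+w\cdot\p_\xi X\equiv0$ for all orthonormal pairs. Write the symmetric gradient of $X$ as $e=\phi I+e^0$ with $\tr e^0=0$. We have proved that
\begin{equation}\label{e:CK}
e^0\equiv0,\qquad\nabla b\equiv0 .
\end{equation}

\emph{Step 4: removal of the gauge.} The Saint-Venant operator annihilates $e$. With summation over $k$, its contraction reads
\[
\Delta e_{ij}+\p_i\p_je_{kk}-\p_i\p_ke_{kj}-\p_j\p_ke_{ki}=0 .
\]
This expresses $\nabla^2\phi+(\Delta\phi)I$, and hence $\nabla^2\phi$, linearly in terms of $\nabla^2e^0$. Also $\p_i\p_jX_k=\p_ie_{jk}+\p_je_{ik}-\p_ke_{ij}$. So $\nabla^3X$ is a constant linear function of $\nabla^2e^0$. Differentiating \eqref{e:CK} twice, we find that $Y=(X,b)$ satisfies
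\[
|\nabla^3Y|\le C\big(|Y|+|\nabla Y|+|\nabla^2Y|\big)+C_\eps r^{2-\eps}\qquad\text{on }\mathcal C_p
\]
for all admissible $(p,r)$. The function $Y$ vanishes on the nonempty open set $V\cap\mathcal C_p$. Gronwall's inequality for $(Y,\nabla Y,\nabla^2Y)$, along segments that start in this set, gives $|Y|\le C_\eps r^{2-\eps}$ on $\mathcal C_p$. Hence $Y\in\Oo_2$.

Now $m\in\Oo_2$ by \eqref{e:gauge}, and $D\in\Oo_2$ by \eqref{e:E2}. So \eqref{e:imp} applies with $n=2$. Since $p\in\overline{\mathcal C_p}$, this proves (i).

Under the hypothesis of (ii), every element of $\Oo_2$ vanishes on $O$. By \eqref{e:approx}, $Uf=m_*f$ on $O$ for $f\in C_c^\infty(\tilde M)$, and by density for all $f$. Then $U^*g=m_*g$ for $g\in L^2(O)$, so $m_*^2=1$ on $O$. Since $m_*$ is continuous and $m_*(0)=1$, (ii) follows.
\end{proof}

\section{Recovery of the parameters}\label{s:rec}

\subsubsection*{Sketch of the proof of Theorem \ref{t:main}}

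We recover the Taylor series of the parameters on $\Gamma$ and attach the same cap to both bodies. The data then produce an intertwining operator for which the cap is matched. It remains to extend a matched set across a point of its boundary. In the \textbf{first part} we combine Propositions \ref{p:normal}, \ref{p:thin} and \ref{p:symbol} into a differential inequality for the distance of $Z$ from the diagonal. It shows that $U$ is the identity near the point. In the \textbf{second part} we recover the density from an elliptic equation, and then the remaining parameters.

\subsection{Preliminary results}

\subsubsection{Recovery at the boundary}

Results of the following type go back to \cite{Rob,RachRes}. Appendix \ref{a:bd} gives a proof under our hypotheses.

\begin{prop}\label{p:bd}
Under the assumptions of Theorem \ref{t:main}, the parameters of the two bodies agree to infinite order on $\Gamma$.
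\end{prop}

\subsubsection{Construction of the intertwining operator}

Choose $T'$ with $\max(T_\Gamma,\tilde T_\Gamma)<T'<T$. Push the common part of the boundary outward along the normal by a small nonnegative function in $C_c^\infty(\Gamma)$. This gives smooth domains $M\supset\Omega$ and $\tilde M\supset\tilde\Omega$ with a common cap
\[
V_0=M\setminus\overline\Omega=\tilde M\setminus\overline{\tilde\Omega}.
\]
By Proposition \ref{p:bd}, the two sets of parameters have smooth extensions that satisfy \eqref{e:pos} and agree on $V_0$. We take the function positive on a sufficiently large compact subset of $\Gamma$. Then every point of $M$, and every point of $\tilde M$, has shear distance less than $T'$ from $V_0$.

\begin{prop}\label{p:U}
There is a real unitary operator $U:L^2(\tilde M)\to L^2(M)$ that satisfies \eqref{e:int} and for which $V_0$ is matched.
\end{prop}

\begin{proof}
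Let $u$ solve the Dirichlet problem for $\rho\p_t^2-L$ in $M$, with zero initial data and a source in $C_c^\infty((0,2T)\times V_0)$. Its trace on $\p\Omega$ is smooth and supported in $\Gamma$. Solve the second equation in $\tilde\Omega$ with this boundary value, and extend the solution by $u$ to $V_0$. The displacements and the tractions agree across $\Gamma$. We thus obtain the unique weak solution in $\tilde M$ with the same source. So the solutions for the two bodies agree on $(0,2T)\times V_0$. By Duhamel's formula, and since $\rho=\tilde\rho$ on $V_0$,
\[
(\Cs(t)f,g)=(\tilde\Cs(t)f,g),\qquad f,g\in L^2(V_0),\quad|t|<2T .
\]
In view of \eqref{e:cos}, the rule
\[
U\tilde\Cs(s)f=\Cs(s)f,\qquad f\in L^2(V_0),\quad|s|<T,
\]
preserves inner products. It therefore defines a real isometry between the linear spans.

Both spans are dense, even if we require $|s|<T'$. Indeed, if $g$ is orthogonal to all these $\Cs(s)f$, then $\Cs(s)g=0$ on $V_0$ for $|s|<T'$, and $g=0$ by Corollary \ref{c:ucp}. So $U$ extends to a unitary operator.

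By \eqref{e:cos}, identity \eqref{e:int} holds on a dense set for $|t|<T-T'$. It extends to all $t$ because $\Cs(2t)=2\Cs(t)^2-I$. Finally, $s=0$ gives $Uf=f$, and hence $U^*f=f$, for $f\in L^2(V_0)$. Taking adjoints shows that $V_0$ is matched.
\end{proof}

\subsection{Proof of Theorem \ref{t:main} and removal of the gauge}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $U$ be given by Proposition \ref{p:U}. The union $V_{\max}$ of all matched sets is matched and nonempty. We claim that it is a union of components of $M\cap\tilde M$.

Suppose not. Then there is an open ball in $V_{\max}$ whose closure lies in $M\cap\tilde M$ and contains a point outside $V_{\max}$. The class of equations \eqref{e:wave} is invariant under rigid motions. So we may assume that this point is $0$ and that \eqref{e:V} holds. We reach a contradiction by showing that a ball about $0$ is matched.

\medskip
\textbf{First part.} Choose a basis $\ell_1,\ell_2,\ell_3$ of $\RR^3$ so close to $e_3$ that $\p_{\xi_3}q_J(0,\ell_i)>0$ for all $i$ and both $J$. Put $\|z\|=\max_i|\ell_i\cdot z|$ and $\psi(x)=x_3+2\gamma|x'|^2$. For small $t\ge0$ define
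\[
r(t)=\max\{\|x-y\|:(x,y)\in Z,\ x\in B,\ \psi(x)\le t\},
\]
with $B$ as in Proposition \ref{p:symbol}. Only points with $\delta(x)\ge0$ can give a nonzero value. For those points $\delta(x)\le t$ and $|x|\le C\sqrt t$. By Proposition \ref{p:thin} the maximum exists, $r$ is upper semicontinuous, $r(0)=0$, and
\begin{equation}\label{e:small}
r(t)=o(t)\qquad\text{as }t\to0 .
\end{equation}
Since $8\gamma r_1<1$, we have $\psi\le\psi(p)$ on $\mathcal C_p$. Hence Proposition \ref{p:symbol}(i) gives, for $p$ near $0$ with $\psi(p)\geq0$,
\begin{equation}\label{e:disc}
|q_J(p,\xi)-\tilde q_J(p,\xi)|\le C\,r(\psi(p))\,|\xi|^2,\qquad J=P,S .
\end{equation}

We next show that there are $c_0,C_1>0$ with the following property for all small $t_0>0$. If $g\in C^2([0,t_0])$ satisfies $0<g'\le c_0$ and $g\ge r$, and if $g(t_1)=r(t_1)$ for some $t_1\in(0,t_0)$, then
\begin{equation}\label{e:ode}
g'(t_1)\le C_1g(t_1).
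\end{equation}
Let $(x_1,y_1)$ realize $r(t_1)>0$. Both points are within $C\sqrt{t_0}$ of the origin. Since $g$ is strictly increasing, $\psi(x_1)=t_1$. For one of the six vectors $\ell=\pm\ell_i$, the function
\[
\ell\cdot(y-x)-g(\psi(x))
\]
has the local maximum $0$ on $Z$ at $(x_1,y_1)$. Proposition \ref{p:normal} gives
\[
q_J\big(x_1,\ell+g'(t_1)\nabla\psi(x_1)\big)=\tilde q_{J'}(y_1,\ell).
\]
If $c_0$ and $t_0$ are small, the two sides are close to $q_J(0,\ell)$ and $q_{J'}(0,\ell)$. This forces $J=J'$. Subtract $q_J(x_1,\ell)$ from both sides. The left side then has modulus at least $c\,g'(t_1)$, because $\nabla\psi(x_1)$ is close to $e_3$ and $\p_{\xi_3}q_J(0,\ell)\ne0$. By \eqref{e:disc}, the right side has modulus at most $C|x_1-y_1|+Cr(t_1)\le C'g(t_1)$. This proves \eqref{e:ode}.

Now let $\alpha\ge0$ be the least number for which
\[
g(t)=\alpha e^{2C_1t}+\frac{c_0}{2t_0^2}\Big(t-\frac{t_0}2\Big)_+^3
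\]
dominates $r$ on $[0,t_0]$. Then $\alpha\le r(t_0)$. Using \eqref{e:small}, we fix $t_0$ so small that
\[
r(t_0)<\frac{c_0t_0}{16},\qquad 2C_1e^{2C_1t_0}r(t_0)\le\frac{c_0}2,\qquad C_1t_0\le6 .
\]
Suppose that $\alpha>0$. Then $C_1g<g'\le c_0$ on $[0,t_0]$. By upper semicontinuity, $g=r$ at some $t_1$, and $t_1$ is neither $0$ nor $t_0$. This contradicts \eqref{e:ode}.

Hence $\alpha=0$ and $r(t_0/2)=0$. By Proposition \ref{p:symbol}(ii), there is a ball $O$ about $0$ on which $Uf=f$ for all $f$.

\medskip
\textbf{Second part.} Since $U$ is unitary, it fixes every $f\in C_c^\infty(O)$. From $AU=U\tilde A$ we get
\begin{equation}\label{e:conj}
\rho^{-1/2}L\rho^{-1/2}=\tilde\rho^{-1/2}\tilde L\tilde\rho^{-1/2}\qquad\text{in }O .
\end{equation}
Both $L$ and $\tilde L$ annihilate constant vectors. Therefore $w=(\sqrt\rho-\sqrt{\tilde\rho})e_1$ solves the elliptic system $Aw=0$ in $O$. It vanishes on $O\cap V$. Regard $w$ as a time independent solution of the wave equation. Corollary \ref{c:ucp} gives $w=0$, so $\rho=\tilde\rho$ in $O$.

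Now \eqref{e:conj} says that $L=\tilde L$ in $O$. The principal symbols give $H=\tilde H$ and $\lambda+\mu=\tilde\lambda+\tilde\mu$. By \eqref{e:L}, applying $L-\tilde L$ to $u(x)=x$ then gives $-2\nabla(\mu-\tilde\mu)=0$. Since $\mu=\tilde\mu$ on $O\cap V$, the same holds in $O$. Consequently $\lambda=\tilde\lambda$ and $R=\tilde R$ in $O$. So $O$ is matched, and the claim is proved.

\medskip
It remains to compare the domains. Suppose that $x_0\in M\cap\p V_{\max}$. By the claim, $x_0\in\p\tilde M$. Take $f\in C_c^\infty(M)$ with $f(x_0)\ne0$. The function $U^*f\in D(\tilde A^\infty)$ is continuous up to $\p\tilde M$ and vanishes there, yet it equals $f$ on $V_{\max}$. This is impossible. As $M$ is connected, $V_{\max}=M$, and by symmetry $V_{\max}=\tilde M$. Removing the closure of the common cap gives the theorem.
\end{proof}

\section{Conclusion}

For the model \eqref{e:wave}, boundary measurements on any patch determine all the material parameters. The proof uses two properties of the system. The first is unique continuation across every noncharacteristic surface, which makes an intertwining operator almost local. The second is that the lower order part of the intertwining relation leaves only a finite dimensional gauge.

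We have not treated stability, interfaces, or the more general constitutive law of \cite{Man}, in which the stress also splits the shear speed. For that law, both properties would have to be established anew.

\appendix

\section{Proof of Proposition \ref{p:ucp}}\label{a:ucp}

Write $z=(t,x)$ and translate the point to $z=0$. Let $N=(\sigma,\xi)$ be a normal of $\supp u$, so that $N\cdot z\le C_0|z|^2$ on $\supp u$ near $0$. Assume that $\sigma^2\notin\{q_P(0,\xi),q_S(0,\xi)\}$. We show that $u=0$ near $0$, which is a contradiction.

If $\xi=0$, then $\sigma\ne0$, and locally $u=0$ for $\sigma t>C|x|^2$. The energy inequality in the lens $2C|x|^2-\eps<\sigma t<C|x|^2$, whose faces are spacelike for small $\eps$, gives the result. From now on $\xi\ne0$.

Let
\[
\varphi(z)=N\cdot z+\tfrac\beta2(N\cdot z)^2-(C_0+2)|z|^2,\qquad \Q=e^{-\eps hD_t^2/2}e^{\varphi/h},
\]
where $D=-i\p$ and $h\to0$. For each $\beta>0$ we have $\varphi\le-|z|^2$ on $\supp u$ near $0$. The operator $\Q$ commutes with functions of $x$. Since $\varphi$ is quadratic,
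\begin{equation}\label{e:comm}
\Q\,hD_j=\big(hD_j+i\p_j\varphi-\eps(\p_j\p_t\varphi)hD_t\big)\Q .
\end{equation}
Let $\|\cdot\|_k$ denote the semiclassical Sobolev norm of order $k$ on $\RR^4$. We write $\mathcal E$ for any quantity that is $O(e^{-c/h})$ for some $c>0$, with constants that may depend on everything except $h$.

\begin{lemma}\label{l:carl}
Given $K>0$, one can choose $\beta,\eps>0$ and a ball $B_0$ about $0$ with the following property. Let $\mathcal P$ be one of the scalar operators $\p_t^2-q_P(x,\p)$, $\p_t^2-q_S(x,\p)$ and $\Delta_x$. Let $w\in C_c^\infty(B_0)$ be supported in $\{\varphi\le0\}$. Then, for small $h$,
\begin{align}
Kh^{1/2}\|\Q w\|_2&\le\|\Q h^2\mathcal Pw\|_0+\mathcal E,\label{e:C1}\\
\|\Q(hD)^\alpha w\|_0&\le C\|\Q w\|_2+\mathcal E,\qquad|\alpha|\le2,\label{e:C2}
\end{align}
where $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Write $\mathcal P=p(x,D)$, with dual variable $\zeta=(\zeta_0,\zeta_x)$. The real quadratic form $p(0,\cdot)$ is definite on $\{\zeta_0=0\}$, and $p(0,N)\ne0$. By \eqref{e:comm}, $\Q h^2\mathcal P=\mathcal P_h\Q$, where $\mathcal P_h$ is a semiclassical differential operator with principal symbol
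\[
p_\eps(z,\zeta)=p\big(x,\zeta+i\nabla\varphi(z)-\eps\zeta_0\nabla\p_t\varphi\big).
\]
The set $\mathcal Z=\{\zeta:\zeta_0=0,\ p(0,\zeta+iN)=0\}$ is compact and independent of $\beta$ and $\eps$. Put $v=\p_\zeta p(0,\zeta+iN)$. Then $\im(N\cdot v)=2p(0,N)$. Hence, at $z=0$ and for $\zeta\in\mathcal Z$,
\[
\{\re p_0,\im p_0\}=\varphi''(v,\bar v)+O(1)=\beta|N\cdot v|^2+O(1)\ge4\beta\,p(0,N)^2-C,
\]
with $C$ independent of $\beta$. Choose $\beta$ large and then $\eps$ small, so that $\{\re p_\eps,\im p_\eps\}>6K^2\langle\zeta\rangle^4$ on $\{0\}\times\mathcal Z$.

At $z=0$, the function $|p_\eps|^2+\zeta_0^2\langle\zeta\rangle^2$ vanishes only on $\mathcal Z$, and it is at least $c|\zeta|^4$ for large $\zeta$. So for a large $C_2$,
\[
C_2\big(|p_\eps|^2+\zeta_0^2\langle\zeta\rangle^2\big)+\{\re p_\eps,\im p_\eps\}\ge5K^2\langle\zeta\rangle^4
\]
for all $\zeta$ and all $z$ in a small ball $3B_0$. Write $\mathcal P_h=\mathcal P'+i\mathcal P''$ with symmetric $\mathcal P',\mathcal P''$. For $C_2h\le1$,
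\[
\|\mathcal P_hf\|_0^2\ge C_2h\big(\|\mathcal P'f\|_0^2+\|\mathcal P''f\|_0^2\big)+(i[\mathcal P',\mathcal P'']f,f).
\]
The semiclassical G\aa rding inequality now yields, for small $h$,
\begin{equation}\label{e:sub}
2Kh^{1/2}\|f\|_2\le\|\mathcal P_hf\|_0+(C_2h)^{1/2}\|hD_tf\|_1,\qquad f\in C_c^\infty(2B_0).
\end{equation}

Since $\varphi\le0$ on $\supp w$, the function $e^{\varphi/h}w$ is bounded in every $\|\cdot\|_k$. The operator $e^{-\eps hD_t^2/2}$ is convolution in $t$ with a Gaussian of variance $\eps h$. Thus, if $\theta\in C_c^\infty(2B_0)$ equals $1$ near $\overline{B_0}$, then $(1-\theta)\Q w=\mathcal E$ in every Sobolev norm, also with polynomial weights. Splitting the frequencies at $|hD_t|=\eps'$, we moreover get
\[
\|hD_t\Q w\|_1\le\eps'\|\Q w\|_1+\mathcal E\qquad\text{for each }\eps'>0 .
\]
Apply \eqref{e:sub} to $f=\theta\Q w$ and take $\eps'C_2^{1/2}\le K$. This proves \eqref{e:C1}.

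Finally, we may assume that $\eps|\varphi''|\le1$, $h|\varphi''|\le1$, and $|\nabla\varphi-N|\le1$ on $2B_0$. Then \eqref{e:C2} follows from \eqref{e:comm}.
\end{proof}

Let $w=\theta_1u$, where $\theta_1\in C_c^\infty(B_0)$ has small support and equals $1$ near $0$. Then $\varphi\le0$ on $\supp w$, and $F=(\p_t^2+A)w$ is supported where $\varphi\le-c<0$. By \eqref{e:a},
\begin{align*}
\Delta w&=\nabla\dv w-\curl\curl w,\\
(\p_t^2-q_P(x,\p))\dv w&=\dv F+\mathcal B_1w,\\
(\p_t^2-q_S(x,\p))\curl w&=\curl F+\mathcal B_2w,
\end{align*}
where $\mathcal B_1,\mathcal B_2$ are second order operators in $x$ whose coefficients do not depend on $t$. Put $I_1=\|\Q w\|_2$ and $I_2=h\|\Q\dv w\|_2+h\|\Q\curl w\|_2$. Applying Lemma \ref{l:carl} to each component gives
\[
Kh^{1/2}I_1\le CI_2+\mathcal E,\qquad Kh^{1/2}I_2\le ChI_1+\mathcal E,
\]
with $C$ independent of $K$. For $K=2C$ we conclude that $\|\Q w\|_0=O(e^{-c/h})$ for some $c>0$.

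The last step is as in \cite{Tat,Hor97}. Let $f$ be a Schwartz function with compactly supported Fourier transform, and put $\Phi(s)=\int e^{s(\varphi+c)}w\cdot f\,dz$. This entire function has exponential type and is bounded on the imaginary axis. It is bounded on the positive real axis, because
\[
\Phi(1/h)=e^{c/h}\int\Q w\cdot e^{\eps hD_t^2/2}f\,dz .
\]
By the Phragm\'en--Lindel\"of principle, $\Phi$ is bounded for $\re s\ge0$. By the Paley--Wiener theorem, the image of the measure $w\cdot f\,dz$ under $\varphi+c$ is supported in $(-\infty,0]$. Such functions $f$ are dense in $L^2$, so $w=0$ on $\{\varphi>-c\}$. This set is a neighborhood of $0$. \qed

\section{Proof of Proposition \ref{p:bd}}\label{a:bd}

\subsection*{An integral identity}

As in \cite{dHNZ}, we pass to an elliptic problem with a large parameter $\tau$. Let $u$ and $\tilde u$ solve $(\tau^2\rho-L)u=0$ and $(\tau^2\tilde\rho-\tilde L)\tilde u=0$, with the same boundary value $f\in C_c^\infty(\Gamma)$. Let $\chi(t)$ be smooth, with $\chi=0$ near $t=0$ and $\chi=1$ for $t\ge T/2$.

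The wave with boundary value $\chi e^{\tau t}f$ differs from $\chi e^{\tau t}u$ by a wave with zero boundary value and source $-\rho(\chi''+2\tau\chi')e^{\tau t}u$. By the energy estimate for this wave and for its time derivative, its $H^2$ norm at $t=T$ is at most $C\tau^2e^{\tau T/2}\|u\|_{L^2}$. The same holds for the second body. Equality of the data at $t=T$ gives
\begin{equation}\label{e:lap}
\|\Sigma(u)\nu-\tilde\Sigma(\tilde u)\nu\|_{L^2(\Gamma)}\le C\tau^2e^{-\tau T/2}\big(\|u\|_{L^2}+\|\tilde u\|_{L^2}\big).
\end{equation}

Define the symmetric bilinear form $\mathfrak b(u,v)=\int_\Omega(\Sigma(u):\nabla v+\tau^2\rho\,u\cdot v)\,dx$. Let $v$ solve $(\tau^2\tilde\rho-\tilde L)v=0$ with boundary value in $C_c^\infty(\Gamma)$. Let $\chi_0$ be a cutoff that equals $1$ near the supports of both boundary values and is supported in the neighborhood where the domains coincide. Green's formula gives
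\begin{equation}\label{e:aless}
\mathfrak b(u,\chi_0v)-\tilde{\mathfrak b}(\chi_0u,v)=\int_\Gamma\big(\Sigma(u)\nu-\tilde\Sigma(\tilde u)\nu\big)\cdot v\,dS .
\end{equation}

\subsection*{Boundary layers}

Let $d$ be the distance to the boundary and $n=\nabla d$. Assume inductively that, for some $k\ge0$,
\[
(\rho-\tilde\rho,\ \lambda-\tilde\lambda,\ \mu-\tilde\mu,\ H-\tilde H)=d^k(\dot\rho,\dot\lambda,\dot\mu,\dot H)+O(d^{k+1})
\]
locally near $\Gamma$, where the dotted quantities are functions on $\Gamma$. For $k=0$ this is no assumption. It suffices to prove that the dotted quantities vanish.

Near a point of $\Gamma$, take a real function $\phi$ on the boundary with small nonzero tangential gradient $\xi$. For $J=P,S$ define
\[
\zeta_J=i\xi-s_Jn,\qquad\zeta_J'=-i\xi-s_J'n,\qquad q_J(x,\zeta_J)=\tilde q_J(x,\zeta_J')=1,
\]
where $s_J$ and $s_J'$ are the roots close to $q_J(x,n)^{-1/2}$ and $\tilde q_J(x,n)^{-1/2}$. They are smooth, they have positive real parts, and $s_P\ne s_S$. A \emph{mode} of the first body is a pair $(\zeta,\mathbf a)$, where either $\zeta=\mathbf a=\zeta_P$, or $\zeta=\zeta_S$ and $\mathbf a$ is a smooth vector field with $\mathbf a\cdot\zeta_S=0$. In both cases $a(x,\zeta)\mathbf a=\mathbf a$. Modes $(\zeta',\mathbf b)$ of the second body are defined in the same way. We write $s,s'$ for the corresponding roots.

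Extend all these functions constantly along the normals. For a real cutoff $\theta$ with small support, put
\[
u_0=\theta\,\mathbf a\,e^{\tau(i\phi-sd)},\qquad v_0=\theta\,\mathbf b\,e^{\tau(-i\phi-s'd)} .
\]
Then $(\tau^2\rho-L)u_0=O((\tau^2d+\tau)e^{-\tau d\re s})$. Let $u$ and $v$ be the exact solutions with the boundary values of $u_0$ and $v_0$.

Let $\varrho$ be the distance to the normal projection of $\supp\theta$ onto $\Gamma$. For a small $c>0$, put
\[
\|w\|_\tau=\|e^{c\tau\varrho}\nabla w\|_{L^2}+\tau\|e^{c\tau\varrho}w\|_{L^2}.
\]
Test the equation for $u-u_0$ with $e^{2c\tau\varrho}\overline{(u-u_0)}$ and use \eqref{e:L}. We obtain
\[
\|u_0\|_\tau=O(\tau^{1/2}),\qquad\|u-u_0\|_\tau\le C\tau^{-1}\|e^{c\tau\varrho}(\tau^2\rho-L)u_0\|_{L^2}=O(\tau^{-1/2}),
\]
and the same bounds for $v_0$ and $v-v_0$.

The norms of $u$, $\tilde u$ and $v$ grow at most polynomially. So the right side of \eqref{e:aless} is exponentially small by \eqref{e:lap}. The terms on the left that contain $\nabla\chi_0$ are exponentially small as well. The differences of the parameters are $O(\varrho^k)$, so replacing $u,v$ by $u_0,v_0$ in the remaining terms causes an error $O(\tau^{-k})$. Multiply \eqref{e:aless} by $\tau^{k-1}$ and let $\tau\to\infty$. The result is
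\[
\int_\Gamma\frac{k!\,\theta^2F}{(s+s')^{k+1}}\,dS=0,\qquad
F=\dot\lambda(\mathbf a\cdot\zeta)(\mathbf b\cdot\zeta')+\dot\mu(\mathbf a\cdot\zeta')(\mathbf b\cdot\zeta)+(\mathbf a\cdot\mathbf b)(\zeta\cdot\dot H\zeta'+\dot\rho).
\]
Since $\theta$ is arbitrary, $F=0$ for every pair of modes and every small tangential $\xi\neq0$.

\subsection*{Choice of polarizations}

Let $e=n\times\xi$. For every pair of modes, $\zeta\times\zeta'=i(s+s')e\neq0$. First take two shear modes with $\mathbf a=\mathbf b=e$. This gives
\begin{equation}\label{e:SH}
\zeta_S\cdot\dot H\zeta_S'+\dot\rho=0 .
\end{equation}
Next take the shear modes with $\mathbf a=e\times\zeta_S$ and $\mathbf b=e\times\zeta_S'$. Then $\mathbf a\cdot\zeta_S'\ne0$ and $\mathbf b\cdot\zeta_S\ne0$, so $\dot\mu=0$.

Now take $\mathbf a=\zeta_P$ and $\mathbf b=e\times\zeta_S'$. Then $\mathbf a\cdot\mathbf b\ne0$, so $\zeta_P\cdot\dot H\zeta_S'+\dot\rho=0$. Subtracting \eqref{e:SH} and using $s_P\ne s_S$, we get $n\cdot\dot H\zeta_S'=0$. The real part gives $n\cdot\dot Hn=0$, and then $n\cdot\dot H\xi=0$. Hence $\dot Hn=0$.

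Equation \eqref{e:SH} now reads $\xi\cdot\dot H\xi+\dot\rho=0$ for all small tangential $\xi\ne0$. Thus $\dot\rho=0$ and $\dot H=0$. Finally, two pressure modes give $\dot\lambda(\zeta_P\cdot\zeta_P)(\zeta_P'\cdot\zeta_P')=0$, and both brackets are nonzero for small $\xi$. So $\dot\lambda=0$. This completes the induction. \qed

\begin{thebibliography}{99}

\bibitem{Bel} M.~I. Belishev, An approach to multidimensional inverse problems for the wave equation, \emph{Dokl. Akad. Nauk SSSR} 297 (1987).

\bibitem{BK} M.~I. Belishev and Y.~V. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), \emph{Comm. Partial Differential Equations} 17 (1992).

\bibitem{Bha} S.~Bhattacharyya, Local uniqueness of the density from partial boundary data for isotropic elastodynamics, arXiv:1810.03784.

\bibitem{BHKU} S.~Bhattacharyya, M.~V. de Hoop, V.~Katsnelson and G.~Uhlmann, Recovery of piecewise smooth density and Lam\'e parameters from high-frequency exterior Cauchy data, arXiv preprint, March 2022.

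\bibitem{dHNZ} M.~V. de Hoop, G.~Nakamura and J.~Zhai, Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map, arXiv:1803.01091.

\bibitem{DDDZ} H.~Diao, Y.~Dong, U.~Durdiev and W.~Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.

\bibitem{DD} H.~Diao and U.~Durdiev, Unique determination of the Lam\'e parameters in three dimensions, arXiv:2610.14741.

\bibitem{EINT} M.~Eller, V.~Isakov, G.~Nakamura and D.~Tataru, Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems, in \emph{Nonlinear Partial Differential Equations and their Applications}, Coll\`ege de France Seminar XIV, North-Holland, 2002.

\bibitem{HU} S.~Hansen and G.~Uhlmann, Propagation of polarization in elastodynamics with residual stress and travel times, \emph{Math. Ann.} 326 (2003).

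\bibitem{Hoger} A.~Hoger, On the determination of residual stress in an elastic body, \emph{J. Elasticity} 16 (1986).

\bibitem{Hor1} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, second edition, Springer, 1990.

\bibitem{Hor97} L.~H\"ormander, On the uniqueness of the Cauchy problem under partial analyticity assumptions, in \emph{Geometrical Optics and Related Topics}, Birkh\"auser, 1997.

\bibitem{ISSW} J.~Ilmavirta, M.~Salo, H.~Schl\"uter and D.~Windisch, Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map, arXiv:2611.04856.

\bibitem{IK} V.~Isakov and N.~Kim, Carleman estimates with two large parameters for second order operators and applications to elasticity with residual stress, \emph{Appl. Math. (Warsaw)} 35 (2008).

\bibitem{IWY} V.~Isakov, J.-N. Wang and M.~Yamamoto, Uniqueness and stability of determining the residual stress by one measurement, \emph{Comm. Partial Differential Equations} 32 (2007).

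\bibitem{Man} C.-S. Man, Hartig's law and linear elasticity with initial stress, \emph{Inverse Problems} 14 (1998).

\bibitem{NW} G.~Nakamura and J.-N. Wang, Unique continuation for an elasticity system with residual stress and its applications, \emph{SIAM J. Math. Anal.} 35 (2003).

\bibitem{OAel} OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OAcal} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{Rach00} L.~Rachele, An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior, \emph{J. Differential Equations} 162 (2000).

\bibitem{RachDen} L.~Rachele, Uniqueness of the density in an inverse problem for isotropic elastodynamics, \emph{Trans. Amer. Math. Soc.} 355 (2003).

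\bibitem{RachRes} L.~Rachele, Uniqueness in inverse problems for elastic media with residual stress, \emph{Comm. Partial Differential Equations} 28 (2003).

\bibitem{RZ} L.~Robbiano and C.~Zuily, Uniqueness in the Cauchy problem for operators with partially holomorphic coefficients, \emph{Invent. Math.} 131 (1998).

\bibitem{Rob} R.~L. Robertson, Boundary identifiability of residual stress via the Dirichlet to Neumann map, \emph{Inverse Problems} 13 (1997).

\bibitem{SW} V.~Sharafutdinov and J.-N. Wang, Tomography of small residual stresses, \emph{Inverse Problems} 28 (2012).

\bibitem{SUV} P.~Stefanov, G.~Uhlmann and A.~Vasy, Local recovery of the compressional and shear speeds from the hyperbolic DN map, arXiv:1702.08141.

\bibitem{Tat} D.~Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995).

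\end{thebibliography}

\end{document}
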